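\documentclass[a4paper]{article}
\usepackage[top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\usepackage{palatino,amsmath,amsthm,amssymb,cite,enumitem}
\setlist{topsep=0cm,parsep=0cm,itemsep=0cm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RE}{Re}

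\title{Approximate controllability of the Dirac equation\\ at the speed of light}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which states can be approximately reached in a given time by the Dirac equation on $\T^d$ or $\R^d$, $d\geq 2$, when the controls are the amplitudes of finitely many electric potentials. These potentials are analytic, satisfy a non-degeneracy condition and have no common symmetry; a single potential can suffice. We prove that causality is the only obstruction.

In even dimension, the minimum time between two states equals the $\infty$-Wasserstein distance between their probability densities. On $\T^d$, the minimum time for global approximate controllability is thus $\pi\sqrt d$, from every initial state.

In odd dimension, a change of chirality also takes time. The reachable set is then described by the causal order of a two-sheeted space-time, and global approximate controllability holds if and only if the mass is positive. Coulomb potentials of moderate strength on $\R^3$ are allowed.

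The proof follows a scheme of Beauchard, Perrin and Pozzoli for the wave equation: Lie brackets give instantaneous pointwise transformations, which serve to prepare positive states whose propagation can be followed.
\end{abstract}

\section{Introduction}

\subsection{The system}

Let $d\geq 2$ and let $M$ be $\R^d$ or $\T^d=\R^d/2\pi\mathbb{Z}^d$. A relativistic particle of mass $m\geq 0$ in a time-dependent electric field is described by the Dirac equation
\begin{equation}\label{eq:dirac}
i\partial_t\psi=\Big(H+\sum_{\ell=1}^n u_\ell(t)Q_\ell(x)\Big)\psi,
\qquad H=-i\sum_{j=1}^d\alpha_j\partial_j+m\beta+V(x).
\end{equation}
The state $\psi(t)$ lies in the unit sphere $\Sph$ of $L^2=L^2(M,\C^N)$, where $N=2^{\lfloor (d+1)/2\rfloor}$. The control $u:[0,T]\to\R^n$ is piecewise constant, and $Q_1,\dots,Q_n:M\to\R$ are real analytic. The matrices $\alpha_1,\dots,\alpha_d,\beta$ are pairwise anticommuting Hermitian involutions of $\C^N$. We write $\alpha(\xi)=\sum_j\xi_j\alpha_j$ for $\xi\in\R^d$, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2$.

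For odd $d$, the \emph{chirality} $\Gamma=i^{(d-1)/2}\alpha_1\cdots\alpha_d$ is a Hermitian involution that commutes with the $\alpha_j$ and anticommutes with $\beta$. We set
$$\cP=\{I\}\ \text{ if $d$ is even},\qquad \cP=\{P_+,P_-\},\quad P_\pm=\tfrac12(I\pm\Gamma)\ \text{ if $d$ is odd}.$$
Let $\h$ (resp.\ $G$) be the set of Hermitian (resp.\ unitary) matrices that commute with the elements of $\cP$. Throughout, $V:M\to\h$ is measurable and, for some $b<1$ and $C\geq0$,
\begin{equation}\label{eq:V}
\|V\psi\|\leq b\|\nabla\psi\|+C\|\psi\|\qquad\text{for every }\psi\in H^1(M,\C^N).
\end{equation}
This covers all bounded electromagnetic potentials. By Hardy's inequality, it also covers the Coulomb potentials $c/|x|$ on $\R^3$ with $|c|<1/2$. Equation \eqref{eq:dirac} has a unitary propagator (see Section \ref{sec:WP}), and $\psi(t;u,\psi_0)$ denotes its solution with initial value $\psi_0$.

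\begin{definition}
A state $\psi_1$ is \emph{approximately reachable in time $T^+$} from $\psi_0$ if there are times $T_k\geq T$ with $T_k\to T$ and controls $u^k$ such that $\psi(T_k;u^k,\psi_0)\to\psi_1$ in $L^2$. The infimum of such $T\geq 0$ is the \emph{minimum time} $\cT(\psi_0,\psi_1)\in[0,\infty]$. We set $\cT(\psi_0)=\sup_{\psi_1\in\Sph}\cT(\psi_0,\psi_1)$. The system is \emph{globally approximately controllable} if, for each $\psi_0\in\Sph$, the states $\psi(T;u,\psi_0)$, with $T$ and $u$ arbitrary, are dense in $\Sph$.
\end{definition}

Some expected values can only increase along trajectories, whatever the control.

\begin{definition}[Notations $\cL$, $\preceq_T$, $W_\infty$]
\leavevmode
\begin{itemize}
\item An \emph{observable} is a function $\varphi=\sum_{P\in\cP}\varphi_PP$, where each $\varphi_P\in C^1(\R\times M,\R)$ is bounded, together with its first derivatives, on bounded time intervals. We set
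$$\cL\varphi=\sum_{P\in\cP}\big(\partial_t\varphi_P+\alpha(\nabla\varphi_P)\big)P+im[\beta,\varphi].$$
We call $\varphi$ \emph{causal on $[0,T]$} if the Hermitian matrix $\cL\varphi$ is $\geq0$ at each point of $[0,T]\times M$.
\item We write $\psi_0\preceq_T\psi_1$ if $\langle\psi_0,\varphi(0)\psi_0\rangle\leq\langle\psi_1,\varphi(T)\psi_1\rangle$ for every $\varphi$ causal on $[0,T]$.
\item For finite measures $\mu_0,\mu_1$ on a metric space, $W_\infty(\mu_0,\mu_1)\in[0,\infty]$ is the infimum of the $r\geq0$ for which some measure with marginals $\mu_0,\mu_1$ is concentrated on $\{(x,y);\dist(x,y)\leq r\}$. Densities are identified with measures.
\end{itemize}
\end{definition}

The relation $\preceq_T$ involves neither $V$ nor the $Q_\ell$. The following obstruction is essentially known \cite{EM}; a proof is given in Appendix \ref{app:causal}.

\begin{proposition}\label{prop:necessary}
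If $\psi_1$ is approximately reachable in time $T^+$ from $\psi_0$, then $\psi_0\preceq_T\psi_1$. This relation implies $W_\infty(|\psi_0|^2,|\psi_1|^2)\leq T$.
\end{proposition}

In words, probability cannot travel faster than light. This leaves two questions.
\begin{itemize}
\item \emph{Question 1:} Can finitely many electric potentials make the Dirac equation globally approximately controllable, although they do not act directly on the spin?
\item \emph{Question 2:} What is the minimum time? Is the bound imposed by causality attained?
\end{itemize}

\subsection{Main results}

We use two assumptions on the control potentials.
\begin{itemize}[leftmargin=1.2cm]
\item[(H1)] Either $\nabla Q_1,\dots,\nabla Q_n$ span $\R^d$ at some point, or some linear combination of the $Q_\ell$ has a critical point at which the Hessian has $d$ distinct nonzero eigenvalues.
\item[(H2)] If $\sigma$ is an isometry of $M$, $\nu\in\{-1,1\}$, and $Q_\ell\circ\sigma-\nu Q_\ell$ is constant for each $\ell$, then $\sigma$ is the identity.
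\end{itemize}
They can hold with $n=1$; see Proposition \ref{prop:examples}.

\begin{theorem}\label{thm:main}
Assume (H1) and (H2). Let $\psi_0,\psi_1\in\Sph$ and $W=W_\infty(|\psi_0|^2,|\psi_1|^2)$.
\begin{enumerate}
\item For every $T\geq0$, $\psi_1$ is approximately reachable in time $T^+$ from $\psi_0$ if and only if $\psi_0\preceq_T\psi_1$.
\item If $d$ is even, then $\cT(\psi_0,\psi_1)=W$. If moreover $M=\T^d$, then $\cT(\psi_0)=\pi\sqrt d$.
\item If $d$ is odd and $m>0$, then $W\leq\cT(\psi_0,\psi_1)\leq\big(W^2+\frac{\pi^2}{4m^2}\big)^{1/2}$.
\item The system is globally approximately controllable if and only if $d$ is even or $m>0$.
\end{enumerate}
\end{theorem}

Statement \emph{4} answers \emph{Question 1}. Statement \emph{1} answers \emph{Question 2} in every dimension $d\geq 2$, and Statements \emph{2} and \emph{3} make the answer explicit. No regularity or non-vanishing assumption is made on the states.

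\subsection{Detailed results}

We begin with what can be done in zero time. We call \emph{gauge transformation} the multiplication by a measurable map $g:M\to G$.

\begin{theorem}\label{thm:gauge}
\leavevmode
\begin{enumerate}
\item Under (H1) and (H2), $\cT(\psi_0,g\psi_0)=0$ for every $\psi_0\in\Sph$ and every gauge transformation $g$.
\item If $V$ is bounded and (H2) fails, then there are $\psi_0\in\Sph$ and a measurable $g:M\to\{-I,I\}$ such that $\cT(\psi_0,g\psi_0)>0$.
\end{enumerate}
\end{theorem}

Since $\psi_0\preceq_0g\psi_0$, assumption (H2) is necessary in Theorem \ref{thm:main}.\emph{1} when $V$ is bounded.

The next statement contains Theorem \ref{thm:main}.\emph{1}. It also expresses reachability as a linear feasibility problem.

\begin{theorem}\label{thm:equiv}
Assume (H1) and (H2). For $\psi_0,\psi_1\in\Sph$ and $T\geq0$, the following are equivalent:
\begin{itemize}[leftmargin=1cm]
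\item[(i)] $\psi_1$ is approximately reachable in time $T^+$ from $\psi_0$;
\item[(ii)] $\psi_0\preceq_T\psi_1$;
\item[(iii)] there is a finite measure $\varrho$ on $[0,T]\times M$, with values in the nonnegative Hermitian matrices, such that for every smooth compactly supported observable $\varphi$,
$$\int\tr(\cL\varphi\,d\varrho)=\langle\psi_1,\varphi(T)\psi_1\rangle-\langle\psi_0,\varphi(0)\psi_0\rangle;$$
\item[(iv)] $T\geq\cT(\psi_0,\psi_1)$.
\end{itemize}
\end{theorem}

We then compute the minimum time. For odd $d$ and $m>0$, we define the local and global chiral angles of $\psi\in\Sph$ by
$$\theta_\psi(x)=\arccos\frac{|P_+\psi(x)|}{|\psi(x)|}\quad\text{where }\psi(x)\neq0,\qquad\Theta_\psi=\arccos\|P_+\psi\|.$$
Let $\mu_\psi$ be the image of $|\psi|^2dx$ by the map $x\mapsto(x,\theta_\psi(x)/m)$ into the Riemannian product $M\times\R$.

\begin{theorem}\label{thm:time}
Assume (H1) and (H2), and let $\psi_0,\psi_1\in\Sph$.
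\begin{enumerate}
\item If $d$ is even or $m=0$, then $\cT(\psi_0,\psi_1)=\max_{P\in\cP}W_\infty(|P\psi_0|^2,|P\psi_1|^2)$.
\item If $d$ is odd and $m>0$, then
$$\max\Big\{W_\infty(|\psi_0|^2,|\psi_1|^2),\ \frac{|\Theta_{\psi_1}-\Theta_{\psi_0}|}{m}\Big\}\leq\cT(\psi_0,\psi_1)\leq W_\infty(\mu_{\psi_0},\mu_{\psi_1}).$$
\item Let $d$ be odd, $m>0$ and $M=\R^d$. For $j=0,1$, let $(\psi_j^k)_k$ be states with constant chiral angle $\theta_j$, supported in balls centered at $x_j$ whose radii tend to $0$. Then
$$\lim_{k\to\infty}\cT(\psi_0^k,\psi_1^k)=\Big(|x_1-x_0|^2+\frac{(\theta_1-\theta_0)^2}{m^2}\Big)^{1/2}.$$
\end{enumerate}
\end{theorem}

For states with constant chiral angles, the two bounds of Statement \emph{2} coincide if the angles are equal, and also if the densities are equal. Statement \emph{3} is an effect of time dilation: the chiral angle turns at rate at most $m$ per unit of proper time.

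Finally, here are examples, checked in Appendix \ref{app:examples}.

\begin{proposition}\label{prop:examples}
Assumptions (H1) and (H2) hold for
\begin{enumerate}
\item the $2d+1$ potentials $\cos x_j$, $\sin x_j$ ($1\leq j\leq d$), $\cos 2x_1$ on $\T^d$;
\item the potentials $x_1,\dots,x_d$ together with either $|x|^2$ or $e^{-|x|^2/2}$, on $\R^d$;
\item the single potential $\sum_j(jx_j^2+x_j^3+x_j^4)$ on $\R^d$;
\item the single potential $\sum_jj\big(\cos x_j+\cos(2x_j+1)\big)$ on $\T^d$;
\item any single potential in a dense open subset of the real trigonometric polynomials of degree at most $D$ on $\T^d$, for each $D\geq2$.
\end{enumerate}
\end{proposition}

\subsection{Proof strategy}

In \cite{BPP}, Beauchard, Perrin and Pozzoli compute the minimum time of a bilinear wave equation in two stages. Lie brackets first provide instantaneous pointwise transformations of the state. These are used to prepare a positive state, whose propagation attains the bound given by the finite speed of waves. We take this scheme from them. Each stage needs new arguments here.

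\subsubsection{Instantaneous gauge transformations}

Conjugating the drift by a large instantaneous transformation gives the rule
\begin{equation}\label{eq:rule}
fJ\quad\longrightarrow\quad\tfrac12\big(\alpha(\nabla f)J+J\alpha(\nabla f)\big)
\end{equation}
between generators, where $f$ is a scalar function and $J$ a field of Hermitian involutions. Thus a potential $Q$ produces $\alpha(\nabla Q)$, which acts on the spin.

For wave and Schr\"odinger equations, saturation rests on the double commutator of a potential with the drift. For \eqref{eq:dirac} this commutator vanishes. We obtain products from the Clifford relations instead. Together with \eqref{eq:rule}, they generate an algebra of differential invariants of the $Q_\ell$, which separates points when (H2) holds.

\subsubsection{Propagation of positive states}

Fix unit vectors $z_P\in P\C^N$. Our controls realize the transitions
\begin{equation}\label{eq:scheme}
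\psi_0\ \xrightarrow{\ 0^+\ }\ \widehat\psi_0=\sum_{P\in\cP}|P\psi_0|z_P\ \xrightarrow{\ T^+\ }\ \widehat\psi_1=\sum_{P\in\cP}|P\psi_1|z_P\ \xrightarrow{\ 0^+\ }\ \psi_1 .
\end{equation}
In \cite{BPP}, the middle step is a free evolution: it only has to make the profile nonzero, because amplitudes can then be changed at no cost. Equation \eqref{eq:dirac} is unitary, so all the probability has to be carried to its destination. We therefore alternate short free evolutions with gauge transformations. These orient the spinor at each point, and then restore positivity. By averaging, the densities can follow any regularized solution of the linear problem (iii).

\subsection{Bibliographical comments}

\subsubsection{Approximate bilinear control}

Exact controllability is impossible for bounded control operators \cite{BMS}. Galerkin methods such as \cite{CMSB} give approximate controllability when the drift has discrete spectrum, but no sharp time. The saturation method of Agrachev and Sarychev \cite{AS} was brought to bilinear control by Duca and Nersesyan \cite{DN}. It has led to small-time global controllability for linear \cite{BP,Pozzoli} and nonlinear \cite{BCP,Ners1,Ners2} Schr\"odinger equations; see \cite{BP2} for a finite-dimensional counterpart. We borrow the language of STAR operators from \cite{BP,BPP}. Polynomial approximation of generators goes back to ensemble control \cite{LK}, and Stone--Weierstrass arguments are used for saturation in \cite{BDP}.

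\subsubsection{Minimum time}

In finite dimension, minimum times are studied in \cite{KBG,AC} by passing to the quotient by the group of fast motions and convexifying the conjugates of the drift. Our second stage applies this idea with an infinite-dimensional group.

For infinite-dimensional quantum systems, the minimum time is one of the open questions discussed in \cite{BCS}. It is known to be zero in \cite{BCC,BP,Pozzoli}, and to be positive, without its value, in \cite{BCT,BBS}. For the wave equation, \cite{BPP} finds the minimum time for global approximate controllability from a given state on $\T^1$ and $\T^2$. We know of no earlier determination of a nonzero minimum time between arbitrary states of a quantum PDE.

\subsubsection{Dirac equation and causality}

We refer to \cite{Thaller} for the Dirac equation. Campos, Cabrera, Rabitz and Bondar \cite{CCRB} construct space-time dependent electromagnetic fields producing particular motions of wave packets. We are not aware of a previous global controllability theorem for \eqref{eq:dirac}.

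Eckstein and Miller \cite{EM} proved that Dirac densities evolve causally in the sense of optimal transport; see also \cite{Miller}. For odd $d$, the relation $\preceq_T$ is a version of the causal order of two-sheeted space-times, due to Franco and Eckstein \cite{FE}. They computed this order between point states in space-time dimensions $2$ and $4$. The formula of Theorem \ref{thm:time}.\emph{3} is theirs in that geometric setting, and Section \ref{sec:chiral} follows their argument. The link with chiral oscillations is made in \cite{EFM}, where the order is proposed as a constraint on the dynamics. Our contribution is the converse: every pair of causally related states is approximately connected by a control.

\subsection{Structure of the article}

Section \ref{sec:WP} contains preliminaries, and Section \ref{sec:crit} a criterion for following a curve of states. Theorem \ref{thm:gauge} is proved in Section \ref{sec:gauge}, Theorem \ref{thm:equiv} in Section \ref{sec:prop}, and Theorems \ref{thm:time} and \ref{thm:main} in Section \ref{sec:time}. Section \ref{sec:disc} comments on the assumptions and lists open problems.

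\section{Well-posedness and preliminaries}\label{sec:WP}

\subsection{The propagator and the local balance of probability}

By \eqref{eq:V} and the Kato--Rellich theorem, $H$ is self-adjoint on $H^1$, with core $C_c^\infty$. Note also that $V\in L^2_{loc}$.

\begin{proposition}
For $u\in\R^n$, the operator $H_u=H+\sum_\ell u_\ell Q_\ell$ is essentially self-adjoint on $C_c^\infty$, and the domain of its closure embeds in $H^1_{loc}$.
\end{proposition}

\begin{proof}
Only $M=\R^d$ needs an argument. Let $\psi\in D(H_u^*)$, and let $\chi_k=\chi(\cdot/k)$, where $\chi\in C_c^\infty(\R^d,\R)$ equals $1$ near $0$. Then $\chi_k\psi\in D(H_u^*)$ and $H_u^*(\chi_k\psi)=\chi_kH_u^*\psi-i\alpha(\nabla\chi_k)\psi$. The $Q_\ell$ are locally bounded, so $\chi_k\psi\in D(H^*)=H^1$. Being compactly supported, $\chi_k\psi$ lies in the domain of the closure. It converges to $\psi$ in graph norm.
\end{proof}

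The propagator of \eqref{eq:dirac} is obtained by composing the groups $e^{-itH_u}$. For a field $\varrho$ of Hermitian matrices and $P\in\cP$, we set
$$F_P(\varrho)=-\sum_{j=1}^d\partial_j\tr(P\alpha_j\varrho)+m\tr\big(i[\beta,P]\varrho\big).$$
Since $P$ commutes with $\alpha_j$, $V$ and $Q_\ell$, every $\phi\in H^1_{loc}$ satisfies
\begin{equation}\label{eq:balance}
2\RE\big((P\phi)^*(-iH_u\phi)\big)=F_P(\phi\phi^*)\quad\text{a.e. on }M.
\end{equation}

\subsection{Clifford monomials}

For $K\subset\{1,\dots,d\}$, let $\alpha_K$ be the ordered product of the $\alpha_j$, $j\in K$, multiplied by $1$ or $i$ so as to be a Hermitian involution.

\begin{lemma}\label{lem:cliff}
We have $\tr\alpha_K=0$ for $K\neq\emptyset$, and the $\alpha_K$ form a basis of $\h$. Moreover, $\tr(P\alpha_j)=\tr([\beta,P]P')=0$ for $P,P'\in\cP$.
\end{lemma}

\begin{proof}
A matrix that anticommutes with an involution is traceless. Now $\alpha_K$ anticommutes with $\beta$ if $|K|$ is odd, and with each of its factors if $|K|$ is even. Hence the $\alpha_K$ are orthogonal for the trace product. There are $2^d=\dim\h$ of them. Finally, $P\alpha_j$ anticommutes with $\alpha_k$ for $k\neq j$, and $P$ commutes with $P'$.
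\end{proof}

\subsection{STAR operators}

For $\psi,\phi\in L^2$ and $t\geq0$, we set
$$\delta(\psi;t,\phi)=\inf_{T\geq0,\,u}\big(|T-t|+\|\psi(T;u,\psi)-\phi\|\big).$$
Propagators are unitary and controls can be concatenated. Hence $\delta$ is $1$-Lipschitz in each argument, and
\begin{equation}\label{eq:triangle}
\delta(\psi_0;t+t',\psi_2)\leq\delta(\psi_0;t,\psi_1)+\delta(\psi_1;t',\psi_2).
\end{equation}
Moreover, $\delta(\psi;t,\phi)=0$ if and only if $\phi$ is approximately reachable in time $t^+$ from $\psi$. Indeed, a control of duration $T<t$ can be extended by zero, which adds at most $\|e^{-i(t-T)H}\phi-\phi\|$ to the error.

\begin{definition}
A unitary operator $U$ is \emph{small-time approximately reachable} (STAR) if $\delta(\psi;0,U\psi)=0$ for all $\psi\in L^2$. We denote by $\g$ the set of measurable fields $X$ of Hermitian matrices on $M$ such that $e^{isX}$ is STAR for all $s\in\R$.
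\end{definition}

By the above, products and unitary strong limits of STAR operators are STAR. The elements of $\g$ need not be bounded.

\section{A criterion for following a curve}\label{sec:crit}

The next definition adapts the Lie saturate of geometric control \cite{Jurdjevic}. The first coordinate records the time spent.

\begin{definition}
For $\psi\in L^2$, $\cK(\psi)$ is the closed convex cone of $\R\times L^2$ generated by
\begin{itemize}
\item the pairs $(0,-iX\psi)$, where $X\in\g$ and $X\psi\in L^2$;
\item the pairs $(1,-ig^*Hg\psi)$, where $g=e^{iX}$, $X\in\g$ and $g\psi\in H^1$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:track}
Let $c\geq0$ and let $\Psi:[0,S]\to L^2$ be Lipschitz. If $(c,\Psi'(s))\in\cK(\Psi(s))$ for a.e.\ $s$, then $\delta(\Psi(0);cS,\Psi(S))=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: Every $(c,\chi)\in\cK(\psi)$ satisfies $\delta(\psi;hc,\psi+h\chi)=o(h)$ as $h\to0^+$.}
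To each generating pair $(c_j,\chi_j)$ we associate the strongly continuous unitary group $U_j(h)=e^{-ihX}$ or $U_j(h)=g^*e^{-ihH}g$. It satisfies $U_j(h)\psi=\psi+h\chi_j+o(h)$, and $\delta(\phi;hc_j,U_j(h)\phi)=0$ for all $\phi$ and $h\geq0$. For $\lambda_j\geq0$, a telescoping sum and strong continuity give
$$U_1(\lambda_1h)\cdots U_k(\lambda_kh)\psi=\psi+h\sum_j\lambda_j\chi_j+o(h).$$
By \eqref{eq:triangle}, the claim holds for $\sum_j\lambda_j(c_j,\chi_j)$. It passes to the closure because $\delta$ is Lipschitz.

\medskip\noindent\emph{Step 2: Conclusion.}
The function $D(s)=\delta(\Psi(0);cs,\Psi(s))$ is Lipschitz and nonnegative, and $D(0)=0$. By \eqref{eq:triangle} and Step 1, $D(s+h)\leq D(s)+o(h)$ for a.e.\ $s$. Thus $D'\leq0$ a.e., and $D=0$.
\end{proof}

Applying this to the curves $s\mapsto e^{\pm isY}\psi$ gives the following statement.

\begin{lemma}\label{lem:gen}
Let $Y$ be a measurable Hermitian field, and $\mathcal D$ a dense subspace of $L^2$ invariant under the $e^{isY}$. If $Y\psi\in L^2$ and $(0,\pm iY\psi)\in\cK(\psi)$ for every $\psi\in\mathcal D$, then $Y\in\g$.
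\end{lemma}

\section{Small-time approximate control of the gauge}\label{sec:gauge}

This section is devoted to Theorem \ref{thm:gauge}. We derive rules that produce elements of $\g$, build an algebra of functions from them, and show that this algebra separates points.

\subsection{Generated directions}

We call a function \emph{regular} if it is $C^\infty$ on an open subset of $M$ of full measure.

\begin{proposition}\label{prop:rules}
\leavevmode
\begin{enumerate}
\item $\g$ is a real vector space containing the $Q_\ell I$. It is closed under a.e.\ limits of sequences and under $(X,Y)\mapsto i[X,Y]$.
\item Let $f$ be a regular real function and $J$ a regular field of Hermitian involutions. If $fJ\in\g$, then $\frac12\big(\alpha(\nabla f)J+J\alpha(\nabla f)\big)\in\g$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{1.} Let $u$ be the constant control with $u_\ell=s/\tau$ and other components zero. For $\psi\in C_c^\infty$, Duhamel's formula gives
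$$\|e^{-i\tau H_u}\psi-e^{-isQ_\ell}\psi\|\leq\tau\int_0^1\|He^{-irsQ_\ell}\psi\|\,dr\underset{\tau\to0}{\longrightarrow}0.$$
Thus $Q_\ell I\in\g$. If $X_k\to X$ a.e., then $e^{isX_k}\to e^{isX}$ strongly, by dominated convergence. For $X,Y\in\g$, Lemma \ref{lem:gen} with $\mathcal D=\{\psi\in L^2;(|X|+|Y|)\psi\in L^2\}$ gives $X+Y\in\g$; here $|\cdot|$ is the matrix norm. Finally, $e^{irX}Ye^{-irX}\in\g$ because its exponentials are products of STAR operators, and $i[X,Y]$ is the pointwise limit of $(e^{irX}Ye^{-irX}-Y)/r$.

\medskip\noindent\emph{2.} Let $f,J$ be smooth on the open set $\Omega$ of full measure, and let $\psi\in C_c^\infty(\Omega,\C^N)$. Write $\alpha(\nabla f)J=Y+Z$, where $Y$ is the field in the statement and $Z=\frac12[\alpha(\nabla f),J]$. Then $Y$ commutes with $J$, and $Z$ anticommutes with $J$. The field $g_\lambda=e^{i\lambda fJ}=\cos(\lambda f)+i\sin(\lambda f)J$ satisfies
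$$\partial_jg_\lambda=i\lambda(\partial_jf)Jg_\lambda+i\sin(\lambda f)\partial_jJ.$$
Since $V\in L^2_{loc}$, we get in $L^2$, as $\lambda\to+\infty$,
$$\lambda^{-1}g_\lambda^*Hg_\lambda\psi=g_\lambda^*(Y+Z)g_\lambda\psi+O(\lambda^{-1})=Y\psi+Zg_{2\lambda}\psi+O(\lambda^{-1}).$$
The average of $Zg_{2\lambda}\psi$ over $\lambda\in[k,2k]$ tends to $0$ pointwise on $\{f\neq0\}$ as $k\to\infty$. On $\{f=0\}$ we have $\nabla f=0$ a.e., hence $Z=0$ a.e. So this average tends to $0$ in $L^2$, by dominated convergence.

Averaging the elements $\lambda^{-1}(1,-ig_\lambda^*Hg_\lambda\psi)$ of $\cK(\psi)$, we obtain $(0,-iY\psi)\in\cK(\psi)$. Replacing $f$ by $-f$ gives the other sign. Lemma \ref{lem:gen} applies with $\mathcal D=C_c^\infty(\Omega,\C^N)$.
\end{proof}

Let $\cV_0$ be the space of measurable vector fields $\xi$ such that $\alpha(\xi)\in\g$. We write $\partial_\xi=\xi\cdot\nabla$ and $(\xi\wedge\eta)\zeta=(\eta\cdot\zeta)\xi-(\xi\cdot\zeta)\eta$. Proposition \ref{prop:rules} yields three rules:
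\begin{itemize}[leftmargin=1.2cm]
\item[(R1)] if $f$ is regular and $fI\in\g$, then $\nabla f\in\cV_0$;
\item[(R2)] if $f$ is regular, $e$ is a regular unit vector field and $fe\in\cV_0$, then $(\partial_ef)I\in\g$;
\item[(R3)] if $\xi,\eta,\zeta\in\cV_0$, then $(\xi\wedge\eta)\zeta\in\cV_0$.
\end{itemize}
The first two correspond to $J=I$ and $J=\alpha(e)$. The third comes from the identity $[[\alpha(\xi),\alpha(\eta)],\alpha(\zeta)]=4\alpha((\xi\wedge\eta)\zeta)$.

\subsection{Saturation argument}

Let $\F$ be the field of quotients of real analytic functions on $M$. Its elements are regular, and its nonzero elements are nonzero a.e. We introduce the real vector spaces
$$\begin{aligned}
\cV&=\cV_0\cap\F^d, &\qquad \cS&=\{f\in\F;\ fI\in\g\},\\
\cA&=\{f\in\F;\ f\cV\subset\cV\}, & \cB&=\mathrm{Span}\{\partial_\xi f;\ \xi\in\cV,\ f\in\cA\}.
\end{aligned}$$
Clearly $\cA$ is an algebra containing the constants. We will use repeatedly that a continuous function on $\R\setminus\{0\}$ is a pointwise limit of polynomials on that set. For instance, if $0\neq f\in\cA$ and $\xi\in\cV$, then $\xi/f$ is an a.e.\ limit of elements of $\cV$, so $\xi/f\in\cV$. Thus $\cA$ is a field.

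\begin{lemma}\label{lem:algebra}
Assume that $\cV$ contains two fields that are independent over $\F$. Then, for $\xi,\eta\in\cV$,
$$\xi\cdot\eta\in\cA,\qquad\cB\subset\cS,\qquad\partial_\xi\cS\subset\cA,\qquad\cA\cB\subset\cB,\qquad\cB\cB\subset\cA.$$
\end{lemma}

\begin{proof}
\emph{Step 1: Scalar products.} By polarization, it suffices to prove $|\xi|^2\zeta\in\cV$ for $\xi,\zeta\in\cV$ with $\xi\neq0$. Choose $\eta\in\cV$, independent of $\xi$, such that $\zeta\in\F\xi+\F\eta$. Replacing $\eta$ by $(\xi\wedge\eta)\xi$, we may assume $\xi\cdot\eta=0$. Set $L=\xi\wedge\eta$ and $w=|\xi|^2|\eta|^2$. Then $L\xi=-|\xi|^2\eta$, and $L^2=-w$ on $\F\xi+\F\eta$. By (R3), $\cV$ contains
$$\zeta'=(\xi\wedge L\xi)L\zeta=w|\xi|^2\zeta,$$
and also $w^k\zeta'=(-L^2)^k\zeta'$ for all $k\geq0$. By polynomial approximation it contains $\zeta'/w=|\xi|^2\zeta$.

\medskip\noindent\emph{Step 2: $\cB\subset\cS$.} Let $f\in\cA$ and $0\neq\xi\in\cV$. As above, pick $0\neq\eta\in\cV$ orthogonal to $\xi$. The unit vector fields
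$$e_s=\big(1+s^2|\xi|^2\big)^{-1/2}\Big(\frac{\eta}{|\eta|}+s\xi\Big),\qquad s\in\R,$$
are regular. Since $f,|\xi|^2,|\eta|^2\in\cA$, polynomial approximation gives $fe_s\in\cV_0$. By (R2), $(\partial_{e_s}f)I\in\g$. As $(e_s-e_0)/s\to\xi$ a.e.\ when $s\to0$, we obtain $\partial_\xi f\in\cS$.

\medskip\noindent\emph{Step 3: The other inclusions.} If $f\in\cS$, then $\nabla f\in\cV$ by (R1), so $\partial_\xi f\in\cA$ by Step 1. If $f,h\in\cA$, then $h\partial_\xi f=\partial_{h\xi}f\in\cB$. Finally, for $h\in\cA$ and $f\in\cB$, both $f$ and $hf$ lie in $\cS$. Hence $(\partial_\xi h)f=\partial_\xi(hf)-h\partial_\xi f\in\cA$.
\end{proof}

\begin{lemma}\label{lem:rank}
Under (H1), there are $h_1,\dots,h_d\in\cS$ whose gradients form a basis of $\F^d$ over $\F$.
\end{lemma}

\begin{proof}
In the first case of (H1), we take $d$ of the $Q_\ell$. In the second case, let $Q\in\cS$ have a critical point $x_0$ with Hessian $A$ as in (H1). By (R1), $\xi=\nabla Q\in\cV$.

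\medskip\noindent\emph{Step 1: Two independent fields.} Rule (R2) with $f=|\xi|$ and $e=\xi/|\xi|$ shows that $h=D^2Q(\xi,\xi)/|\xi|^2$ lies in $\cS$. Hence $\nabla h\in\cV$. As $s\to0$, we have in $C^1_{loc}(\R^d\setminus\{0\})$
$$s^{-1}\xi(x_0+sy)\to Ay,\qquad h(x_0+sy)\to h_*(y)=\frac{y\cdot A^3y}{y\cdot A^2y}.$$
The function $h_*$ takes each eigenvalue of $A$ as a value, so it is not constant. Choose $y$ with $\nabla h_*(y)\neq0$ and $y\cdot Ay\neq0$. By homogeneity $y\cdot\nabla h_*(y)=0$, so $Ay$ and $\nabla h_*(y)$ are independent. Therefore $\xi$ and $\nabla h$ are independent near $x_0+sy$ for small $s$, and Lemma \ref{lem:algebra} applies.

\medskip\noindent\emph{Step 2: Full rank.} Let $f_k=\partial_\xi^kQ$. By Lemma \ref{lem:algebra}, $f_k\in\cA$ for odd $k$, and $f_k\in\cB$ for even $k\geq2$. By induction,
$$\nabla f_k(x_0+y)=2^kA^{k+1}y+O(|y|^2).$$
Thus $f_2\neq0$. By the Vandermonde determinant, $\nabla f_0,\dots,\nabla f_{d-1}$ is a basis of $\F^d$. For even $k$, $f_k\in\cS$. For odd $k$, we have $f_2\nabla f_k=\nabla(f_2f_k)-f_k\nabla f_2$ with $f_2,f_2f_k\in\cS$. So the gradients of the elements of $\cS$ span $\F^d$.
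\end{proof}

\subsection{Separation of points}

\begin{proposition}\label{prop:sep}
Under (H1) and (H2), $\cV_0$ contains every measurable vector field.
\end{proposition}

\begin{proof}
Let $\xi_j=\nabla h_j\in\cV$ be given by Lemma \ref{lem:rank}. In particular, Lemma \ref{lem:algebra} applies. Let $\Omega$ be an open set of full measure on which the $\xi_j$ are analytic and pointwise independent.

\medskip\noindent\emph{Step 1: Differential invariants.} Since the $\xi_j$ are gradients,
$$2\,\xi_k\cdot\partial_{\xi_i}\xi_j=\partial_{\xi_i}(\xi_j\cdot\xi_k)+\partial_{\xi_k}(\xi_i\cdot\xi_j)-\partial_{\xi_j}(\xi_i\cdot\xi_k)\in\cB.$$
The Gram matrix $(\xi_i\cdot\xi_j)$ is invertible over the field $\cA$. Hence the coordinates of $\partial_{\xi_i}\xi_j$ in the basis $(\xi_k)$ belong to $\cB$.

Call \emph{invariant of order $p\geq1$} any function $D^pQ_\ell(\xi_{j_1},\dots,\xi_{j_p})$. Invariants of order $1$ lie in $\cA$, and
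$$\begin{aligned}
D^{p+1}Q_\ell(\xi_i,\xi_{j_1},\dots,\xi_{j_p})={}&\partial_{\xi_i}\big(D^pQ_\ell(\xi_{j_1},\dots,\xi_{j_p})\big)\\
&-\sum_{r=1}^pD^pQ_\ell(\xi_{j_1},\dots,\partial_{\xi_i}\xi_{j_r},\dots,\xi_{j_p}).
\end{aligned}$$
By induction and Lemma \ref{lem:algebra}, invariants of odd order lie in $\cA$, and those of even order lie in $\cB$. Let $\Phi$ consist of the $\xi_i\cdot\xi_j$, the invariants of odd order, and the products of two invariants of even order. Then $\Phi\subset\cA$, and its elements are continuous on $\Omega$.

\medskip\noindent\emph{Step 2: $\Phi$ separates the points of $\Omega$.} Suppose that each element of $\Phi$ takes the same value at $x$ and $y$. Then there is $\nu\in\{-1,1\}$ such that $f(y)=\nu f(x)$ for all invariants $f$ of even order. So $f(y)=\nu^{p+1}f(x)$ for all invariants of order $p$. The linear map $R$ defined by $R\xi_j(x)=\nu\xi_j(y)$ is orthogonal, and
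$$D^pQ_\ell(y)(R\,\cdot,\dots,R\,\cdot)=\nu D^pQ_\ell(x)\qquad\text{for all }p\geq1\text{ and all }\ell.$$
Lift $x$, $y$ and the $Q_\ell$ to $\R^d$, and set $\sigma(x')=y+R(x'-x)$. By analyticity, each $Q_\ell\circ\sigma-\nu Q_\ell$ is constant on $\R^d$. If $M=\R^d$, (H2) gives $x=y$.

If $M=\T^d$, consider the group of all isometries of $\R^d$ having this property for some sign. By (H2), its translations are exactly those of $2\pi\mathbb Z^d$. The translations form a normal subgroup, so $\sigma$ induces an isometry of $\T^d$. By (H2) again, $x=y$ in $\T^d$.

\medskip\noindent\emph{Step 3: Conclusion.} By the Stone--Weierstrass theorem, every continuous $f$ is a limit of polynomials in elements of $\Phi$, locally uniformly on $\Omega$. Thus $f\xi_j\in\cV_0$. This extends to measurable $f$ by a.e.\ convergence, and $(\xi_j)$ is a frame on $\Omega$.
\end{proof}

\subsection{Proof of the first statement of Theorem \ref{thm:gauge}}

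\begin{proposition}\label{prop:full}
Under (H1) and (H2), $\g$ contains every measurable map $M\to\h$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:cliff}, we must show that $f\alpha_K\in\g$ for all $K$ and all measurable $f$. It suffices to treat $f=\mathbf 1_B$, where $B$ is a small open cube, since measurable functions are a.e.\ limits of linear combinations of these. Note that $x_j\mathbf 1_B$ (in a chart) is regular, and that its gradient is a.e.\ $\mathbf 1_B$ times the $j$-th basis vector.

The case $|K|=1$ is Proposition \ref{prop:sep}. The case $K=\emptyset$ follows from Proposition \ref{prop:rules}.\emph{2} applied to $x_1\mathbf 1_B$ and $J=\alpha_1$. Assume the claim for some $K\neq\emptyset$, and let $j\notin K$. If $|K|$ is odd, then $i[\alpha_j,\mathbf 1_B\alpha_K]=\pm2\,\mathbf 1_B\alpha_{K\cup\{j\}}$. If $|K|$ is even, then $\alpha_j$ commutes with $\alpha_K$. In this case Proposition \ref{prop:rules}.\emph{2}, applied to $x_j\mathbf 1_B$ and $J=\alpha_K$, gives $\mathbf 1_B\alpha_{K\cup\{j\}}\in\g$.
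\end{proof}

A measurable $g:M\to G$ equals $e^{iX}$ with $X=-i\log g:M\to\h$, for a Borel branch of the logarithm. Thus $g$ is STAR, which proves Theorem \ref{thm:gauge}.\emph{1}.

\subsection{Proof of the second statement of Theorem \ref{thm:gauge}}

Let $\sigma\neq\mathrm{Id}$ be an isometry of $M$, with linear part $R$, such that $Q_\ell\circ\sigma=\nu Q_\ell+c_\ell$. The families $(\alpha_j)$, $(\overline{\alpha_j})$ and $(\sum_kR_{kj}\alpha_k)$ consist of anticommuting Hermitian involutions. As in Lemma \ref{lem:cliff}, their nontrivial ordered products are traceless. They thus define unitary representations of the same finite group with the same character, and these are unitarily equivalent. Hence there is a map $S_0$ of $\C^N$, unitary if $\nu=1$ and antiunitary if $\nu=-1$, such that $S_0\alpha(\xi)=\alpha(R\xi)S_0$. Define $S$ by $(S\psi)(\sigma(x))=S_0\psi(x)$.

Let $H_u^0$ be the Hamiltonian with $m=0$ and $V=0$. On $C_c^\infty$ we have $S(iH_u^0)S^{-1}=i(H_u^0-\sum_\ell u_\ell c_\ell)$. So every propagator $U$ of this massless system satisfies $US=e^{i\vartheta}SU$ for some $\vartheta\in\R$. Since $V$ is bounded, $U$ differs from the propagator of \eqref{eq:dirac} by $O(T)$ in norm, uniformly in the control.

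Choose an open ball $B$ with $\sigma(B)\cap B=\emptyset$. Choose $\phi$ compactly supported in $B$ with $\|\phi\|^2=1/2$, and $\phi'$ orthogonal to $\phi$ with $\phi'(x)=\pm\phi(x)$ at each point. Set $\psi_0=\phi+S\phi$ and $\psi_1=\phi+S\phi'$. Then $\psi_1=g\psi_0$ with $g$ as in the statement. If $\cT(\psi_0,\psi_1)=0$, there are massless propagators $U_k$, over times tending to $0$, such that
$$U_k\phi+e^{i\vartheta_k}SU_k\phi\longrightarrow\phi+S\phi'.$$
By Proposition \ref{prop:necessary}, $U_k\phi$ is supported in $B$ for large $k$. Restricting to $B$ gives $U_k\phi\to\phi$, and then $e^{i\vartheta_k}S\phi\to S\phi'$. This contradicts the orthogonality of $\phi$ and $\phi'$.

\section{Propagation of positive states}\label{sec:prop}

We now assume (H1) and (H2), and prove Theorem \ref{thm:equiv}. The main point is the middle transition in \eqref{eq:scheme}.

\subsection{Averaging spinors}

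Let $z=\sum_Pz_P$, and let $p(g)=(gz)(gz)^*$ for $g\in G$. Consider the compact convex set
$$\cC=\{q\text{ Hermitian};\ q\geq0,\ \tr(Pq)=1\text{ for all }P\in\cP\},$$
and its element $q_*=\sum_PP/\tr P$. For $\kappa\in(0,1)$, the set $\cC_\kappa=(1-\kappa)\cC+\kappa q_*$ is a compact subset of the relative interior of $\cC$. Neighborhoods below are taken in the affine span of $\cC$. The following lemma is a case of the construction of paths with prescribed barycenter used in convex integration \cite{Gromov}.

\begin{lemma}\label{lem:average}
There are a neighborhood $O$ of $\cC_\kappa$ and a smooth map $g:O\times[0,1]\to G$ such that $\int_0^1p(g(q,s))\,ds=q$ for all $q\in O$.
\end{lemma}

\begin{proof}
\emph{Step 1: $\cC$ is the convex hull of $p(G)$.} For even $d$ this is the spectral theorem. Let $d$ be odd and $q\in\cC$. The Hermitian matrix $q^{1/2}\Gamma q^{1/2}$ is traceless. So it has zero diagonal in the orthonormal basis $(b_k)$ obtained from an eigenbasis by discrete Fourier transform. The vectors $\phi_k=q^{1/2}b_k$ then satisfy $|P_+\phi_k|=|P_-\phi_k|=:r_k$, so that $\phi_k=r_kg_kz$ with $g_k\in G$. Hence $q=\sum_k\phi_k\phi_k^*=\sum_kr_k^2p(g_k)$, and $\sum_kr_k^2=\tr(P_+q)=1$.

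\medskip\noindent\emph{Step 2: Construction.} By Step 1 and compactness, some finite subset of $p(G)$ has a convex hull containing a neighborhood of $\cC_\kappa$. As $G$ is connected, there is a smooth path $\gamma:[0,1]\to G$ such that $p\circ\gamma$ visits this subset. Consider the barycenters $\int_0^1p(\gamma(y))w(y)\,dy$, where $w$ is a smooth positive probability density. They form a convex set whose closure contains a neighborhood of $\cC_\kappa$. By convexity, the set itself contains such a neighborhood.

Each point of $\cC_\kappa$ is thus interior to a simplex whose vertices are such barycenters. Barycentric coordinates and a partition of unity give a smooth function $w(q,y)>0$, for $q$ near $\cC_\kappa$, with
$$\int_0^1w(q,y)\,dy=1,\qquad\int_0^1p(\gamma(y))w(q,y)\,dy=q.$$
Define the smooth function $y(q,s)$ by $\int_0^{y(q,s)}w(q,y')\,dy'=s$, and set $g(q,s)=\gamma(y(q,s))$.
\end{proof}

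\subsection{Admissible directions at a positive state}

\begin{proposition}\label{prop:directions}
Let $\varrho$ be a smooth field of positive definite matrices on $M$, with $\tr\varrho\in L^1$ and
\begin{equation}\label{eq:loglip}
-C\varrho\leq\partial_j\varrho\leq C\varrho,\qquad j=1,\dots,d.
\end{equation}
Set
$$a_P=\sqrt{\tr(P\varrho)},\qquad\Psi=\sum_{P\in\cP}a_Pz_P,\qquad\chi=\sum_{P\in\cP}\frac{F_P(\varrho)}{2a_P}z_P.$$
Then $|\chi|\leq C'|\Psi|$ with $C'=C'(C,d,m)$, and $(1,\chi)\in\cK(\Psi)$.
\end{proposition}

\begin{proof}
\emph{Step 1: Normalization.} Let $a=\sum_Pa_PP$ and $q=a^{-1}\varrho a^{-1}:M\to\cC$. By \eqref{eq:loglip}, $|\partial_ja_P|\leq Ca_P/2$ and $-Cq\leq a^{-1}(\partial_j\varrho)a^{-1}\leq Cq$. Hence $\Psi\in H^1$, and $\|q\|_{W^{1,\infty}}$ is bounded in terms of $C$ and $d$. For a Hermitian field $q'\in W^{1,\infty}$, we have
$$F_P(aq'a)=-\sum_j\partial_j\big(a_P^2\tr(P\alpha_jq')\big)+m\,a_P\tr\big(i(a\beta P-P\beta a)q'\big).$$
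Therefore $\chi[q']=\sum_PF_P(aq'a)z_P/(2a_P)$ satisfies $|\chi[q']|\leq C''\|q'\|_{W^{1,\infty}}|\Psi|$. This gives the bound on $\chi=\chi[q]$. It also shows that $\chi[q_\kappa]\to\chi$ in $L^2$ as $\kappa\to0$, where $q_\kappa=(1-\kappa)q+\kappa q_*$. It remains to prove that $(1,\chi[q_\kappa])\in\cK(\Psi)$.

\medskip\noindent\emph{Step 2: Averaged drift.} Let $g_s(x)=g(q_\kappa(x),s)$, with $g$ from Lemma \ref{lem:average}. The first derivatives of $g_s$ are bounded uniformly in $s$, so $\phi_s=g_s\Psi=ag_sz$ depends continuously on $s$ in $H^1$. By Proposition \ref{prop:full}, $(1,-ig_s^*H\phi_s)\in\cK(\Psi)$. By convexity,
$$(1,\widetilde\chi)\in\cK(\Psi),\qquad\text{where}\quad\widetilde\chi=-i\int_0^1g_s^*H\phi_s\,ds.$$
We have $P\phi_s=a_Pg_sz_P$ and $\phi_s\phi_s^*=a\,p(g_s)\,a$. Thus \eqref{eq:balance} and the linearity of $F_P$ give
$$2a_P\RE(z_P^*\widetilde\chi)=\int_0^1F_P(\phi_s\phi_s^*)\,ds=F_P(aq_\kappa a).$$

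\noindent\emph{Step 3: Restoring positivity.} By Step 2, $r=\chi[q_\kappa]-\widetilde\chi\in L^2$ satisfies $\RE(z_P^*r)=0$ for all $P$. Set $w_P=iPr$, so that $z_P^*w_P$ is real. The field
$$X=\sum_{P\in\cP}a_P^{-1}\big(w_Pz_P^*+z_Pw_P^*-(z_P^*w_P)z_Pz_P^*\big)$$
takes values in $\h$ and satisfies $-iX\Psi=r$. By Proposition \ref{prop:full}, $(0,r)\in\cK(\Psi)$. Adding $(1,\widetilde\chi)$ ends the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:equiv}}

The implication (i)$\Rightarrow$(ii) is Proposition \ref{prop:necessary}.

\medskip\noindent\emph{Proof of (ii)$\Rightarrow$(iii).} This is a standard duality argument. Set $E(\varphi)=\langle\psi_1,\varphi(T)\psi_1\rangle-\langle\psi_0,\varphi(0)\psi_0\rangle$. Let $\mathcal X$ be the space of continuous Hermitian fields on $[0,T]\times M$, vanishing at infinity if $M=\R^d$. For $Y\in\mathcal X$, let $\lambda(Y)$ be the supremum over $[0,T]\times M$ of the largest eigenvalue of $Y$. The functional $\lambda$ is sublinear.

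If $\varphi$ is a smooth compactly supported observable, then $\lambda(\cL\varphi)\,tI-\varphi$ is causal on $[0,T]$. By (ii), $E(\varphi)\leq T\lambda(\cL\varphi)$. In particular, $E(\varphi)$ depends only on $\cL\varphi\in\mathcal X$. By the Hahn--Banach theorem, there is a linear form $\Lambda\leq T\lambda$ on $\mathcal X$ with $\Lambda(\cL\varphi)=E(\varphi)$. It is bounded, and $\Lambda(Y)\leq0$ when $Y\leq0$. The Riesz representation theorem gives $\varrho$.

\medskip\noindent\emph{Proof of (iii)$\Rightarrow$(i).} Extend $\varrho$ to $\R\times M$ by the density $\sum_P|P\psi_0|^2P/\tr P$ for $t<0$, and by $\sum_P|P\psi_1|^2P/\tr P$ for $t>T$. By Lemma \ref{lem:cliff}, these two parts contribute $-E(\varphi)$ to $\int\tr(\cL\varphi\,d\varrho)$. Thus (iii) becomes
\begin{equation}\label{eq:relaxed}
\partial_t\tr(P\varrho)=F_P(\varrho)\quad\text{in }\mathcal D'(\R\times M),\qquad P\in\cP.
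\end{equation}
For $\varepsilon>0$, let $k_\varepsilon$ be the probability density on $\R^d$ proportional to $\exp(-\sqrt{1+|x/\varepsilon|^2})$, periodized if $M=\T^d$. It satisfies $|\partial_jk_\varepsilon|\leq k_\varepsilon/\varepsilon$. Let $j_\varepsilon\in C_c^\infty(-\varepsilon,\varepsilon)$ be a probability density, and set
$$\varrho^\varepsilon=(j_\varepsilon\otimes k_\varepsilon)*\varrho+\varepsilon k_\varepsilon(x)I.$$
This field is smooth and positive definite. It solves \eqref{eq:relaxed}, because the equation has constant coefficients and $F_P(k_\varepsilon I)=0$. Since $\varrho\geq0$, it satisfies \eqref{eq:loglip} with $C=1/\varepsilon$. Moreover, $\tr\varrho^\varepsilon(t)$ is bounded in $L^1$ uniformly in $t$.

Let $\Psi^\varepsilon(t)$ and $\chi^\varepsilon(t)$ be associated with $\varrho^\varepsilon(t)$ by Proposition \ref{prop:directions}. Equation \eqref{eq:relaxed} means that $\partial_t\Psi^\varepsilon=\chi^\varepsilon$ pointwise, and $\chi^\varepsilon(t)$ is bounded in $L^2$. So $\Psi^\varepsilon$ is a Lipschitz curve in $L^2$, with derivative $\chi^\varepsilon(t)$ for a.e.\ $t$. Propositions \ref{prop:directions} and \ref{prop:track} give
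$$\delta\big(\Psi^\varepsilon(-\varepsilon);T+2\varepsilon,\Psi^\varepsilon(T+\varepsilon)\big)=0.$$
As $\varepsilon\to0$, $\tr(P\varrho^\varepsilon(-\varepsilon))=k_\varepsilon*|P\psi_0|^2+\varepsilon k_\varepsilon\tr P$ tends to $|P\psi_0|^2$ in $L^1$. Its square root thus tends to $|P\psi_0|$ in $L^2$. With the notation of \eqref{eq:scheme}, $\Psi^\varepsilon(-\varepsilon)\to\widehat\psi_0$, and likewise $\Psi^\varepsilon(T+\varepsilon)\to\widehat\psi_1$. Hence $\delta(\widehat\psi_0;T,\widehat\psi_1)=0$.

Finally, $|P\widehat\psi_j|=|P\psi_j|$ for all $P$, so $\widehat\psi_j$ and $\psi_j$ differ by a gauge transformation. Theorem \ref{thm:gauge}.\emph{1} and \eqref{eq:triangle} give (i).

\medskip\noindent\emph{Equivalence with (iv).} The set of $T$ satisfying (i) is closed, since $\delta$ is continuous. If $\varphi$ is causal on $[0,T']$, then $\tr(P)\,\partial_t\varphi_P=\tr(P\cL\varphi)\geq0$ on that interval, by Lemma \ref{lem:cliff}. So $\psi_0\preceq_T\psi_1$ implies $\psi_0\preceq_{T'}\psi_1$ for $T'\geq T$. This set is therefore $[\cT(\psi_0,\psi_1),\infty)$.

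\section{Minimum time for approximate controllability}\label{sec:time}

By Theorem \ref{thm:equiv}, $\cT(\psi_0,\psi_1)$ is the least $T$ with $\psi_0\preceq_T\psi_1$. We now study this relation, which proves Theorem \ref{thm:time}, and then deduce Theorem \ref{thm:main}.

\subsection{Even dimension or zero mass}

Here $m[\beta,\varphi]=0$. The matrix $\alpha(\xi)$ has both eigenvalues $\pm|\xi|$ on $P\C^N$, by Lemma \ref{lem:cliff}. So $\varphi$ is causal if and only if $\partial_t\varphi_P\geq|\nabla\varphi_P|$ for each $P$. The components $\varphi_P$ can be chosen independently. By Lemma \ref{lem:strassen} in the appendix, $\psi_0\preceq_T\psi_1$ holds if and only if $W_\infty(|P\psi_0|^2,|P\psi_1|^2)\leq T$ for each $P$. This is Theorem \ref{thm:time}.\emph{1}.

\subsection{Odd dimension and positive mass}\label{sec:chiral}

The matrix $\beta'=i\beta\Gamma$ is a Hermitian involution that anticommutes with $\Gamma$ and with the $\alpha_j$. Let $a_\theta=\cos\theta\,P_++\sin\theta\,P_-$ and $\varphi_\pm=\varphi_{P_\pm}$. Then
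$$i[\beta,\varphi]=(\varphi_+-\varphi_-)\beta',\qquad a_\theta\beta'a_\theta=\sin\theta\cos\theta\,\beta',\qquad(\alpha(\xi)+s\beta')^2=|\xi|^2+s^2.$$
We set $\varphi^\sharp(t,x,\theta)=\cos^2\theta\,\varphi_+(t,x)+\sin^2\theta\,\varphi_-(t,x)$, so that
\begin{equation}\label{eq:lift}
\langle\psi,\varphi(t)\psi\rangle=\int\varphi^\sharp(t,x,ms)\,d\mu_\psi(x,s).
\end{equation}

\noindent\emph{Proof of the second statement of Theorem \ref{thm:time}.} The first lower bound is Proposition \ref{prop:necessary}. Along a trajectory, identity \eqref{eq:ehrenfest} below with $\varphi=P_+$ shows that $y=\|P_+\psi\|^2$ satisfies $|y'|=m|\langle\psi,\beta'\psi\rangle|\leq2m\sqrt{y(1-y)}$. So $\Theta_{\psi(t)}$ is $m$-Lipschitz, which gives the second lower bound.

Let $T>W_\infty(\mu_{\psi_0},\mu_{\psi_1})$, and let $\varphi$ be causal on $[0,T]$. Join two points $(x_0,\theta_0/m)$ and $(x_1,\theta_1/m)$ at distance at most $T$ by a minimizing geodesic $(x(t),\theta(t)/m)$, $t\in[0,T]$. Its velocity $(v,\omega)$ satisfies $|v|^2+\omega^2\leq1$. Therefore
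$$\varrho=\frac2N\,a_\theta\big(I+\alpha(v)-\omega\beta'\big)a_\theta\geq0.$$
The anticommutation relations give
$$\tr(P_+\varrho)=\cos^2\theta,\quad\tr(P_-\varrho)=\sin^2\theta,\quad\tr(P_\pm\alpha_j\varrho)=v_j\tr(P_\pm\varrho),\quad\tr(\beta'\varrho)=-\omega\sin2\theta.$$
Since $\theta'=m\omega$, we obtain $\frac{d}{dt}\varphi^\sharp(t,x(t),\theta(t))=\tr(\varrho\,\cL\varphi)\geq0$. Thus $\varphi^\sharp(0,x_0,\theta_0)\leq\varphi^\sharp(T,x_1,\theta_1)$. We integrate this against a coupling of $\mu_{\psi_0}$ and $\mu_{\psi_1}$ concentrated on such pairs. By \eqref{eq:lift}, $\psi_0\preceq_T\psi_1$.

\medskip\noindent\emph{Proof of the third statement of Theorem \ref{thm:time}.} Let $T_*$ be the claimed limit. The second statement gives $\limsup\cT(\psi_0^k,\psi_1^k)\leq T_*$, and settles the case $\theta_0=\theta_1$. Replacing $\Gamma$ by $-\Gamma$ if necessary, we assume $\theta_0<\theta_1$. Let $|x_1-x_0|<T<T_*$. By \eqref{eq:lift} and Theorem \ref{thm:equiv}, it suffices to find $\varphi$ causal on $[0,T]$ such that
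\begin{equation}\label{eq:violate}
\varphi^\sharp(0,x_0,\theta_0)>0>\varphi^\sharp(T,x_1,\theta_1).
\end{equation}
Let $v=(x_1-x_0)/T$, $\gamma=(1-|v|^2)^{-1/2}$ and $\vartheta(t,x)=c+m\gamma(t-v\cdot(x-x_0))$. We have
$$\vartheta(T,x_1)-\vartheta(0,x_0)=m\sqrt{T^2-|x_1-x_0|^2}<\theta_1-\theta_0,$$
so we can choose $c$ with $\theta_0<\vartheta(0,x_0)<\vartheta(T,x_1)<\theta_1$. On the set $\{0<\vartheta<\pi/2\}$, the function $\varphi^0=\tan\vartheta\,P_+-\cot\vartheta\,P_-$ satisfies \eqref{eq:violate}. Since $\gamma^2|v|^2+1=\gamma^2$, it also satisfies
$$\cL\varphi^0=m\,a_\vartheta^{-1}\big(\gamma-\gamma\alpha(v)+\beta'\big)a_\vartheta^{-1}\geq0.$$

It remains to make $\varphi^0$ global. Consider the compact sets
$$D_\varepsilon=\{(t,x);\ 0\leq t\leq T,\ |x-x_0|\leq t+\varepsilon,\ |x-x_1|\leq T-t+\varepsilon\}.$$
On $D_0$ we have $\vartheta(0,x_0)\leq\vartheta\leq\vartheta(T,x_1)$. Hence, for small $\varepsilon>0$, there is a smooth cutoff $\chi$, compactly supported in $\{0<\vartheta<\pi/2\}$ and equal to $1$ near $D_\varepsilon$. Let $h(s)=-\arctan(\min(s,0)^2)$ and
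$$f(t,x)=h\Big(t+\varepsilon-\sqrt{\varepsilon^2+|x-x_0|^2}\Big)-h\Big(T-t+\varepsilon-\sqrt{\varepsilon^2+|x-x_1|^2}\Big).$$
Then $f(0,x_0)=f(T,x_1)=0$. On $[0,T]\times\R^d$, the matrix $\cL(fI)$ is nonnegative, and it is positive definite outside $D_\varepsilon$. By compactness, $\varphi=\chi\varphi^0+CfI$ is causal for $C$ large. It satisfies \eqref{eq:violate}.

\subsection{Proof of Theorem \ref{thm:main}}

Statement \emph{1} is part of Theorem \ref{thm:equiv}.

The first formula of Statement \emph{2} is Theorem \ref{thm:time}.\emph{1}. On $\T^d$, $W$ is at most the diameter $\pi\sqrt d$. This value is approached by targets concentrating at $x+(\pi,\dots,\pi)$, where $x$ is any point of the support of $|\psi_0|^2dx$.

Statement \emph{3} follows from Theorem \ref{thm:time}.\emph{2}. Indeed, a coupling of the densities lifts to a coupling of $\mu_{\psi_0}$ and $\mu_{\psi_1}$, and chiral angles lie in $[0,\pi/2]$.

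If $d$ is even or $m>0$, Statements \emph{2} and \emph{3} show that $\cT$ is finite between compactly supported states. These are dense in $\Sph$ and propagators are isometries, so the system is globally approximately controllable. If $d$ is odd and $m=0$, then $\|P_+\psi\|$ is conserved by \eqref{eq:ehrenfest}. This proves Statement \emph{4}.

\section{Discussion, open problems}\label{sec:disc}

\subsection{The assumptions on the potentials}

The sign $\nu=-1$ in (H2) reflects charge conjugation. The potentials $1,\cos x_j,\sin x_j$ used in \cite{BPP} violate (H2) with this sign, through the translation by $(\pi,\dots,\pi)$. By Theorem \ref{thm:gauge}.\emph{2}, they do not attain the causal bound when $V$ is bounded. This is the reason for the mode $\cos2x_1$ in Proposition \ref{prop:examples}.

Assumption (H1) is used only in Lemma \ref{lem:rank}. We do not know whether it can be removed. The case $d=1$ is not covered: rule (R3) is then void.

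\subsection{Odd dimension and size of the controls}

For odd $d$ and $m>0$, Theorem \ref{thm:equiv} determines the minimum time, but we have closed formulas only in the cases given by Theorem \ref{thm:time}. On $\T^d$ we obtain $\pi\sqrt d\leq\cT(\psi_0)\leq\pi\sqrt{d+1/(4m^2)}$. An explicit value remains to be found.

Our controls are large, and our trajectories are not confined to the positive spectral subspace of $H$. The results concern the one-particle equation \eqref{eq:dirac}, which ignores pair creation. The minimum time under an amplitude or energy constraint is a different problem.

\appendix
\section{Appendix}

\subsection{Causality}\label{app:causal}

\begin{lemma}\label{lem:strassen}
Let $\mu_0,\mu_1$ be finite measures on $M$ and $T\geq0$. Then $W_\infty(\mu_0,\mu_1)\leq T$ if and only if $\int f(0)\,d\mu_0\leq\int f(T)\,d\mu_1$ for every scalar observable $f$ with $\partial_tf\geq|\nabla f|$ on $[0,T]\times M$.
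\end{lemma}

\begin{proof}
Such an $f$ is nondecreasing along curves of speed at most $1$. Hence $f(0,x)\leq f(T,y)+\varepsilon\|\nabla f(T)\|_{L^\infty}$ when $\dist(x,y)\leq T+\varepsilon$. Integrating against couplings gives the direct implication.

Conversely, $f=\pm1$ shows that the masses are equal. Let $A\subset M$ be closed and nonempty. Let $d_\varepsilon$ be smooth and $1$-Lipschitz, with $|d_\varepsilon-\dist(\cdot,A)|\leq\varepsilon$. Let $h$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-2\varepsilon]$ and to $1$ on $[-\varepsilon,\infty)$. Taking $f=h(t-d_\varepsilon(x))$ and letting $\varepsilon\to0$, we get
$$\mu_0(A)\leq\mu_1\big(\{x;\ \dist(x,A)\leq T\}\big).$$
Strassen's theorem \cite[Theorem 11]{Strassen} states that two measures of equal mass satisfying this inequality for all closed $A$ have a coupling concentrated on $\{\dist(x,y)\leq T\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:necessary}]
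For a constant control and an initial state in the domain of $H_u$, \eqref{eq:balance} gives $\partial_t|P\psi|^2=F_P(\psi\psi^*)$. We multiply by $\varphi_P$, sum over $P$ and integrate by parts. On $\R^d$ we insert a cutoff $\chi(x/k)$ and let $k\to\infty$. This yields, for every observable,
\begin{equation}\label{eq:ehrenfest}
\langle\psi(t),\varphi(t)\psi(t)\rangle-\langle\psi_0,\varphi(0)\psi_0\rangle=\int_0^t\langle\psi(s),\cL\varphi(s)\psi(s)\rangle\,ds.
\end{equation}
The identity extends to $L^2$ data by density, and to piecewise constant controls by concatenation. If $\varphi$ is causal on $[0,T]$ and $t\in[T,T+1]$, the right side is at least $-C(t-T)$, with $C$ independent of the control. Passing to the limit gives $\psi_0\preceq_T\psi_1$. The last claim follows from Lemma \ref{lem:strassen}, since $fI$ is causal when $\partial_tf\geq|\nabla f|$.
\end{proof}

\subsection{Examples of control potentials}\label{app:examples}

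We prove Proposition \ref{prop:examples}. Below, $\sigma(x)=Rx+b$ and $\nu$ are as in (H2). In the first two cases, the gradients span $\R^d$ at every point.

\medskip\noindent\emph{1.} The potentials have zero mean, so the constants in (H2) vanish and $e^{i\sigma(x)_j}=\nu e^{ix_j}$. Then $\cos2x_1$ is invariant under $\sigma$. This forces $\nu=1$ and $\sigma=\mathrm{Id}$.

\medskip\noindent\emph{2.} The linear potentials give $R=\nu I$. The only critical point of the last potential is $0$, so $b=0$. This potential is even and not constant, so $\nu=1$.

\medskip\noindent\emph{3.} The only critical point is $0$, with Hessian $2\,\mathrm{diag}(1,\dots,d)$. This gives (H1). It also gives $b=0$, $\nu=1$ and $R$ diagonal. The cubic terms force $R=I$.

\medskip\noindent\emph{4 and 5.} Let $c_j$ and $c_j'$ be the Fourier coefficients of $Q$ along $e^{ix_j}$ and $e^{2ix_j}$. We claim that (H2) holds if
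\begin{equation}\label{eq:fourier}
\text{the $|c_j|$ are nonzero and distinct},\qquad (c_j'/c_j^2)^2\notin\R\quad\text{for all }j.
\end{equation}
Indeed, $R$ is a signed permutation matrix, and the first condition makes it diagonal. If $R_{jj}=-1$, then $c_je^{ib_j}=\nu\overline{c_j}$ and $c_j'e^{2ib_j}=\nu\overline{c_j'}$, so $(c_j'/c_j^2)^2$ is real. Hence $R=I$. Then $e^{ib_j}=e^{2ib_j}=\nu$, so $\sigma=\mathrm{Id}$.

The potential in \emph{4} has $c_j=j/2$ and $c_j'=je^{i}/2$, so it satisfies \eqref{eq:fourier}. Let $s_0$ be a critical point of $f(s)=\cos s+\cos(2s+1)$. If $f''(s_0)=0$, we would have $1=4\sin^2(2s_0+1)+16\cos^2(2s_0+1)$, which is impossible. So the Hessian $f''(s_0)\,\mathrm{diag}(1,\dots,d)$ at $(s_0,\dots,s_0)$ gives (H1).

For \emph{5}, condition \eqref{eq:fourier} is open and dense. The second case of (H1) is open by the implicit function theorem. To see that it is dense, let $y$ be a critical point of $Q$ with Hessian $A$, and add $s\sum_jj\cos(x_j-y_j)$ to $Q$. Then $y$ remains critical, with Hessian $A-s\,\mathrm{diag}(1,\dots,d)$. Its determinant and the discriminant of its characteristic polynomial are polynomials in $s$, nonzero for large $s$. They thus vanish for only finitely many $s$.

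\end{document}
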